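\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\epsilon}
\renewcommand{\O}{\Omega}
\newcommand{\N}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remk}{Remark}

\begin{document}

\title{On faithful suborbits of primitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite primitive permutation group with point stabiliser $H$. We prove that $H$ acts faithfully on at least one of its orbits. Equivalently, there exists $g \in G$ such that $H \cap H^g$ contains no nontrivial normal subgroup of $H$. This answers a question going back to work of Manning in 1927. The proof combines a local analysis of the minimal normal subgroups of $H$ with fixed point ratio estimates and the subgroup structure of the almost simple groups.
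\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G \leqs {\rm Sym}(\O)$ be a primitive permutation group on a finite set $\O$ and let $H = G_{\a}$ be a point stabiliser. The orbits of $H$ on $\O$ are the \emph{suborbits} of $G$, their lengths are the \emph{subdegrees}, and the groups that $H$ induces on them are the \emph{subconstituents}. A suborbit is \emph{faithful} if $H$ acts faithfully on it.

It is a classical problem to determine how much of $H$ can be seen in a single subconstituent. Jordan proved that every prime divisor of $|H|$ divides the order of the group induced on each suborbit other than $\{\a\}$, and Manning \cite{Man} showed that if all these groups are primitive, then they are all faithful (see \cite[Sections 17 and 18]{Wie}). The Sims conjecture, proved by Cameron, Praeger, Saxl and Seitz \cite{CPSS}, bounds $|H|$ in terms of any nontrivial subdegree. However, these results do not tell us whether $G$ always has a faithful suborbit. This question goes back to Manning's paper \cite{Man}; see also Goldschmidt and Scott \cite{GS}. As far as we know, it has not been answered in general. Our main result gives a positive answer.

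\begin{theorem}\label{t:main1}
Every finite primitive permutation group has a faithful suborbit.
\end{theorem}

In particular, $H$ is isomorphic to a transitive subgroup of $S_d$ for some subdegree $d$. The Galois correspondence gives the following reformulation.

\begin{corol}\label{c:galois}
Let $f$ be a separable irreducible polynomial over a field $k$, let $a$ be a root of $f$ and assume that no field lies strictly between $k$ and $k(a)$. Then some irreducible factor of $f$ over $k(a)$ has the same splitting field over $k(a)$ as $f$.
\end{corol}

The proof of Theorem \ref{t:main1} depends on the classification of finite simple groups, but its main ingredient is the following criterion, which does not. For a prime $p$, let $M_p$ be the product of the minimal normal subgroups of $H$ that are $p$-groups. This is a completely reducible $\mathbb{F}_pH$-module, and it is nonzero precisely when $p$ divides the order of the Fitting subgroup $F(H)$. We write ${\rm fpr}(x)$ for the proportion of points of $\O$ fixed by $x$.

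\begin{theorem}\label{t:main2}
Let $G$ be a finite primitive permutation group with point stabiliser $H$ and let $p$ be a prime divisor of $|F(H)|$. Then $G$ has a faithful suborbit if any one of the following holds:
\begin{itemize}
\item[{\rm (i)}] $H$ has a normal subgroup of order $p$.
\item[{\rm (ii)}] The irreducible $H$-submodules of $M_p$ are all isomorphic.
\item[{\rm (iii)}] $M_p$ has composition length at most $2$, and ${\rm fpr}(x) \leqs 1/3$ for all $1 \ne x \in G$.
\end{itemize}
\end{theorem}

\begin{remk}
Let us make some comments on these statements.
\begin{itemize}
\item[{\rm (a)}] Faithful suborbits can be scarce. Let $G = S_m$ act on $k$-element subsets, where $2 \leqs k < m/2$. The sets disjoint from $\a$ form an unfaithful suborbit, and for fixed $k$ the proportion of points in this suborbit tends to $1$ as $m \to \infty$. If $k=2$, then there is exactly one faithful suborbit.
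\item[{\rm (b)}] Primitivity is needed in Theorem \ref{t:main1}. In the action of $C_2 \wr C_3$ on $6$ points we have $|H|=4$ and every subdegree is at most $2$.
\item[{\rm (c)}] Finiteness is also needed. The automorphism group of the cubic tree is primitive on edges, with infinite stabilisers and finite suborbits.
\item[{\rm (d)}] The proof of Theorem \ref{t:main2} uses only classical local methods, and we make no claim that its individual steps have no counterpart in earlier work such as \cite{GS,Wie}. Our contribution is the unconditional statement in Theorem \ref{t:main1}.
\end{itemize}
\end{remk}

A point lies in a faithful suborbit if and only if it is moved by every minimal normal subgroup of $H$. The probability that a random point fails this test is therefore bounded by a sum of fixed point ratios. This is an adaptation of the probabilistic method for bases due to Liebeck and Shalev \cite{LSh}, and Guest and Spiga \cite{GuS} use a similar estimate to study regular cycles. By a theorem of Burness and Guralnick \cite{BG}, each term in the sum is at most $1/3$, with known exceptions. The difficulty is that the number of terms is unbounded, as one sees by taking $H$ to be the normaliser of a torus in a group of Lie type. We overcome this by showing that it suffices to work with a single prime, which we are free to choose.

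Theorem \ref{t:main2} is proved in Section \ref{s:local}. In Section \ref{s:red} we reduce Theorem \ref{t:main1} to almost simple groups, and these are handled in Section \ref{s:as}. No new computer calculations are required.

Our notation for simple groups, and for the \emph{type} of a subgroup of a classical group, follows \cite{KL}. We use the conventions of \cite{Atlas} for group extensions. The \emph{rank} of an abelian group is its minimal number of generators. A subgroup \emph{moves} a point if it is not contained in the stabiliser of that point.

\section{Proof of Theorem \ref{t:main2}}\label{s:local}

Let $G \leqs {\rm Sym}(\O)$ be a primitive group of degree $n$ and set $H = G_{\a}$. For $\b \in \O$, let $\N(\b)$ be the set of minimal normal subgroups of $G_{\b}$, let $\N_p(\b)$ be the set of $p$-groups in $\N(\b)$ and let $M_p(\b)$ be their product, so $M_p = M_p(\a)$. Since $G_{\b}$ is maximal and core-free, we have
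\begin{equation}\label{e:norm}
C_G(Y) \leqs N_G(Y) = G_{\b} \quad \mbox{for all $Y \in \N(\b)$.}
\end{equation}
The kernel of $G_{\b}$ on the orbit containing $\gamma$ is the largest normal subgroup of $G_{\b}$ fixing $\gamma$. So $G$ has no faithful suborbit if and only if the following holds:
\begin{equation}\label{e:star}\tag{$\star$}
\mbox{\emph{for all $\b,\gamma \in \O$, some member of $\N(\b)$ fixes $\gamma$.}}
\end{equation}

We start with a well known observation.

\begin{lem}\label{l:reg}
If \eqref{e:star} holds, then $G$ has no regular normal subgroup. In particular, $O_p(G)=1$ for every prime $p$.
\end{lem}

\begin{proof}
Suppose $R$ is a regular normal subgroup. Fix $1 \ne x \in R$ and choose $X \in \N(\a)$ fixing $\a^x$. Then $X$ centralises $x$, so $x \in H$ by \eqref{e:norm}. This contradicts the regularity of $R$. The last assertion follows because an abelian minimal normal subgroup of $G$ is regular.
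\end{proof}

The next lemma is the key to separating the primes.

\begin{lem}\label{l:key}
Assume \eqref{e:star}. Let $s$ be a prime and suppose $Y \in \N(\b)$ is not an $s$-group. Then every $s$-subgroup $R$ of $G$ normalised by $Y$ fixes $\b$ and is centralised by $Y$.
\end{lem}

\begin{proof}
Since $Y$ is characteristically simple, we have $O_s(Y)=1$ and $Y$ is generated by $s'$-elements. In particular, $Y \cap R=1$.

Suppose there exists $x \in R$ with $\gamma = \b^x \ne \b$. Then $Y^x \in \N(\gamma)$, and $Y^x \ne Y$ by \eqref{e:norm}. Set $L = \la Y, Y^x \ra$ and $R_0 = L \cap R$. Since $L \leqs RY = RY^x$, we have
\[
L = R_0Y = R_0Y^x, \qquad R_0 = O_s(L).
\]
If $Y$ were normal in $L$, then $L/Y$ would be an $s$-group, forcing $Y^x \leqs Y$. So $Y$ is not normal in $L$, and similarly neither is $Y^x$. It follows that $Y^x$ moves $\b$ and $Y$ moves $\gamma$.

By \eqref{e:star}, some $Z \in \N(\gamma)$ fixes $\b$. Then $Z$ and $Y^x$ are distinct minimal normal subgroups of $G_{\gamma}$, so they commute. Also $Z$ normalises $Y$, since $Z \leqs G_{\b}$. Therefore $Z$ normalises $L$ and $R_0$, and it acts trivially on $L/R_0 = R_0Y^x/R_0$. This gives $[Y,Z] \leqs Y \cap R_0 = 1$. But now $Y \leqs C_G(Z) \leqs G_{\gamma}$, which is a contradiction.

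We conclude that $R$ fixes $\b$. Hence $R$ normalises $Y$ and $[R,Y] \leqs R \cap Y=1$.
\end{proof}

\begin{lem}\label{l:same}
Assume \eqref{e:star}. If $X \in \N_p(\a)$ moves $\b$, then there exists $Y \in \N_p(\b)$ such that $Y$ fixes $\a$ and $[X,Y] \ne 1$.
\end{lem}

\begin{proof}
Choose $Y \in \N(\b)$ fixing $\a$. Then $Y$ normalises the $p$-group $X$, which moves $\b$, so $Y$ is a $p$-group by Lemma \ref{l:key}. Moreover, $X \not\leqs C_G(Y)$ by \eqref{e:norm}.
\end{proof}

We can now establish our criterion.

\begin{proof}[Proof of Theorem \ref{t:main2}]
In each case we assume \eqref{e:star} and derive a contradiction.

First consider (i). A normal subgroup $X$ of $H$ of order $p$ moves some point, and every $p$-subgroup of $H$ centralises $X$. This contradicts Lemma \ref{l:same}.

Next consider (ii) and set $A = M_p(\a)$. Since $O_p(G)=1$, the Baer--Suzuki theorem provides a point $\b$ such that $L = \la A,B \ra$ is not a $p$-group, where $B = M_p(\b)$. Neither of $A$ and $B$ normalises the other, so $A$ moves $\b$ and $B$ moves $\a$. By applying Lemma \ref{l:same} twice, we obtain $X \in \N_p(\a)$ fixing $\b$ and $Y \in \N_p(\b)$ fixing $\a$. These abelian groups normalise each other, so $[X,Y] \leqs X \cap Y$ and
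\[
[X,Y,Y] = [Y,X,X]=1.
\]
Now $A$ is a direct sum of copies of the $G_{\a}$-module $X$, and $Y \leqs G_{\a}$, so $[A,Y,Y]=1$. Similarly, $B$ is a direct sum of copies of the $G_{\b}$-module $Y$, so \eqref{e:norm} gives $C_G(Y) = C_G(B)$. Therefore
\[
[A,Y] \leqs A \cap C_G(B) \leqs Z(L).
\]
Since $[B,Y]=1$, it follows that $Y$ lies in the second centre of $L$. Hence $L'$ centralises $Y$, and so it centralises $B$. By symmetry, $L'$ also centralises $A$. Thus $L$ is nilpotent. But $L$ is generated by $p$-elements, so it is a $p$-group, contrary to the choice of $\b$.

Finally, consider (iii). By (ii), we may assume $M_p$ is the direct sum of two non-isomorphic irreducible modules, so $\N_p(\a) = \{X_1,X_2\}$. For $\b = \a^g$, set $X_i(\b) = X_i^g$, which does not depend on the choice of $g$. Define
\[
\Delta_i = \{ \b \in \O \,:\, \mbox{$X_i$ fixes $\b$} \}, \qquad
\Delta_i^* = \{ \b \in \O \,:\, \mbox{$X_i(\b)$ fixes $\a$} \}.
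\]
By counting the pairs $(\b,\gamma)$ such that $X_i(\b)$ fixes $\gamma$ in two ways, we see that $|\Delta_i^*| = |\Delta_i| \leqs n/3$. Lemma \ref{l:same} gives $\O = \Delta_1 \cup \Delta_1^* \cup \Delta_2^*$. All three sets contain $\a$, so $n \leqs n-2$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{t:main1}, reduction to almost simple groups}\label{s:red}

\begin{thm}\label{t:red}
A counterexample to Theorem \ref{t:main1} of minimal degree is almost simple.
\end{thm}

\begin{proof}
Let $G$ be such a counterexample and suppose it is not almost simple. By Lemma \ref{l:reg}, $G$ has no regular normal subgroup, so it has a unique minimal normal subgroup $M$. By the O'Nan--Scott theorem \cite{LPS}, $G$ is of simple diagonal type or product type. In each case we choose a point $\b$ and show that the kernel $K$ of $H$ on $\b^H$ is trivial.

First assume $G$ has diagonal type. Here $M = T^k$ with $T$ nonabelian simple and $k \geqs 2$, and $\O$ is the set of right cosets of the diagonal subgroup $D$ of $M$. Taking $\a = D$, we have
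\[
{\rm Inn}(T) \leqs H \leqs {\rm Aut}(T) \times S_k
\]
and $H$ is transitive on the $k$ coordinates. Set $\b = D(t,1, \ldots, 1)$, where $t^2 \ne 1$. The simple normal subgroup ${\rm Inn}(T)$ of $H$ moves $\b$, so it meets $K$ trivially. Thus $K$ centralises ${\rm Inn}(T)$, which means that $K \leqs S_k$. An element of $S_k$ fixing $\b$ must fix the first coordinate (for $k=2$, this is because $t^2 \ne 1$). Since $K$ is normal in $H$, it fixes every coordinate and thus $K=1$.

Now assume $G \leqs L \wr S_k$ has its product action on $\O = \Gamma^k$, with $k \geqs 2$. Here $L \leqs {\rm Sym}(\Gamma)$ is primitive and nonregular, $M = {\rm soc}(L)^k$ and $G$ is transitive on the coordinates. We may assume that the stabiliser in $G$ of the first coordinate induces $L$ on $\Gamma$ (see \cite[Chapter 5]{PS}). Set $\a = (\gamma, \ldots, \gamma)$. Since $G = MH$, the group $H$ is transitive on the coordinates. Since ${\rm soc}(L)^{k-1}$ is transitive on $\Gamma^{k-1}$, the stabiliser in $H$ of the first coordinate induces $L_{\gamma}$ on $\Gamma$.

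By minimality, $L_{\gamma}$ is faithful on the orbit of some point $\delta \ne \gamma$. Set $\b = (\delta,\gamma, \ldots, \gamma)$. Then $K$ fixes the first coordinate, as this is the only one in which $\a$ and $\b$ differ. The group induced by $K$ on this coordinate is normal in $L_{\gamma}$ and fixes $\delta$, so it is trivial. By normality, the same is true in every coordinate and once again $K=1$.
\end{proof}

\section{Proof of Theorem \ref{t:main1}, $G$ almost simple}\label{s:as}

It remains to prove the following result.

\begin{thm}\label{t:as}
Every finite almost simple primitive group has a faithful suborbit.
\end{thm}

Throughout this section, we assume that $G$ is an almost simple primitive group satisfying \eqref{e:star}. Let $G_0$ be the socle of $G$ and set $H_0 = H \cap G_0$. By Theorem \ref{t:main2}(i), every minimal normal subgroup of $H$ is noncyclic. We will often use the fact that $M_p$ centralises $F(H)$ and every component of $H$.

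\subsection{Preliminaries on groups of Lie type}\label{ss:prel}

We treat the Tits group ${}^2F_4(2)'$ as a sporadic group. In this subsection, $G_0$ is a group of Lie type in characteristic $r$. Write $G_0 = O^{r'}(\bar{G}_{\sigma})$, where $\bar{G}$ is a simple algebraic group of adjoint type and $\sigma$ is a Steinberg endomorphism. We need two standard facts, the first of which is the Borel--Tits theorem (see \cite[Sections 2.6 and 3.1]{GLS}).
\begin{itemize}
\item[{\rm (P1)}] If $R$ is a nontrivial $r$-subgroup of $G_0$, then $N_G(R)$ normalises a proper parabolic subgroup of $G_0$.
\item[{\rm (P2)}] If $P$ is a proper parabolic subgroup of $G_0$, then $C_{\bar{G}_{\sigma}}(O_r(P)) \leqs O_r(P)$.
\end{itemize}

\begin{lem}\label{l:inn}
We have $M_p \leqs \bar{G}_{\sigma}$. Moreover, $M_p \leqs G_0$ unless $G_0 = {\rm P\O}_8^{+}(q)$, $q$ is odd, $p=2$ and $M_p/(M_p \cap G_0)$ is an irreducible $H$-module of order $4$.
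\end{lem}

\begin{proof}
Suppose $X \in \N_p(\a)$ is not contained in $G_0$. Since $G = G_0H$, the group $X$ maps isomorphically onto a noncyclic minimal normal subgroup of $G/G_0$. Now ${\rm Out}(G_0)$ is supersoluble unless $G_0 = {\rm P\O}_8^{+}(q)$ with $q=r^f$ odd, in which case ${\rm Out}(G_0) = S_4 \times C_f$ (see \cite[Section 2.5]{GLS}). In the latter case, the quotient of ${\rm Out}(G_0)$ by $\bar{G}_{\sigma}/G_0 = 2^2$ is supersoluble, so the image of $X$ is $\bar{G}_{\sigma}/G_0$.
\end{proof}

\begin{lem}\label{l:par}
We have $O_r(H)=1$. In particular, $H_0$ is not parabolic.
\end{lem}

\begin{proof}
Suppose otherwise. Then $1 \ne M_r \leqs G_0$ by Lemma \ref{l:inn}, so (P1) and the maximality of $H$ imply that $H_0=P$ is parabolic. Fix a Borel subgroup $B \leqs P$, set $U = O_r(B)$ and let $w \in G_0$ represent the longest element of the Weyl group. Since $w^2 \in B$, the element $w$ interchanges $\a$ and $\b = \a^w$.

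Let $Q$ be the parabolic subgroup containing $B$ that is opposite to $P^w$, so $O_r(Q) \cap P^w=1$. By (P2) we have $Z(U) \leqs O_r(Q)$, and thus no nontrivial element of $Z(U)$ fixes $\b$. Each member of $\N_r(\a)$ is a normal subgroup of $U$, so it meets $Z(U)$ nontrivially and therefore moves $\b$. Conjugating by $w$, we see that each member of $\N_r(\b)$ moves $\a$. This contradicts Lemma \ref{l:same}.
\end{proof}

In the next lemma, a \emph{group of Lie type} may be of any isogeny type and it may be soluble.

\begin{lem}\label{l:sub}
If $F(H) \ne 1$, then no subnormal subgroup of $H_0$ is a group of Lie type in characteristic $r$.
\end{lem}

\begin{proof}
Let $p$ be a prime divisor of $|F(H)|$, so $p \ne r$ by Lemma \ref{l:par}. We claim that $|C_{G_0}(X)|$ is indivisible by $r$ for all $X \in \N_p(\a)$. If not, then (P1) implies that $X$ normalises a proper parabolic subgroup $P$. Then $X$ centralises $O_r(P)$ by Lemma \ref{l:key}. Since $X \leqs \bar{G}_{\sigma}$, this is incompatible with (P2) and the claim follows.

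Now suppose $L$ is a subnormal subgroup of $H_0$ of Lie type in characteristic $r$. If $L$ is insoluble, then $L'$ is a component of $H$ of order divisible by $r$. But $L'$ centralises $M_p$, contradicting the claim. Therefore $L$ is one of
\[
{\rm SL}_2(2), \; {\rm SL}_2(3), \; {\rm L}_2(3), \; {\rm SU}_3(2), \; {\rm U}_3(2), \; {}^2B_2(2),
\]
and in each case $L$ has a unique minimal normal subgroup $L_1$.

Let $X \in \N_p(\a)$. By a theorem of Wielandt, a minimal normal subgroup of a finite group normalises every subnormal subgroup \cite[Theorem 2.6]{Isaacs}. So $X$ normalises $L$, and the claim gives $1 \ne [X,L] \leqs X \cap L$. Hence $L_1 \leqs X$. Since distinct minimal normal subgroups intersect trivially, we deduce that $|\N_p(\a)|=1$. This contradicts Theorem \ref{t:main2}(ii).
\end{proof}

\subsection{Fixed point ratios}\label{ss:fpr}

We now allow $G_0$ to be any nonabelian simple group.

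\begin{lem}\label{l:sets}
The group $G$ is not $A_m$ or $S_m$ acting on $k$-element subsets with $1 \leqs k<m/2$, or on partitions into parts of size $a \geqs 3$.
\end{lem}

\begin{proof}
In the first case, let $\mathcal{E}$ be the set of pairs $\{i,j\}$ with $i \in \a$ and $j \notin \a$. In the second, let $\mathcal{E}$ be the set of pairs $\{i,j\}$ with $i$ and $j$ in different parts of $\a$. In both cases, $H$ is transitive and faithful on $\mathcal{E}$. The map $\{i,j\} \mapsto \a^{(i,j)}$ from $\mathcal{E}$ to $\O$ is $H$-equivariant. It is also injective: for subsets, $\{i,j\}$ is the symmetric difference of $\a$ and $\a^{(i,j)}$, and for partitions, $\{i\}$ and $\{j\}$ are the only singletons in their common refinement. So the image of $\mathcal{E}$ is a faithful suborbit.
\end{proof}

\begin{lem}\label{l:third}
We have ${\rm fpr}(x) \leqs 1/3$ for all $1 \ne x \in G$.
\end{lem}

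\begin{proof}
By \cite[Theorem 4 and Table 2]{BG}, an almost simple primitive group that violates this bound is permutation isomorphic to one of the following:
\begin{itemize}
\item[{\rm (a)}] $A_m$ or $S_m$ acting on subsets, or $S_m$ acting on partitions into two equal parts.
\item[{\rm (b)}] ${\rm M}_{22}{:}2$ of degree $22$, or ${\rm Sp}_{m}(2)$ with $m \geqs 6$ and $H = {\rm O}_m^{\pm}(2)$.
\item[{\rm (c)}] A classical group with $H_0$ parabolic.
\item[{\rm (d)}] An orthogonal group of dimension at least $7$ over $\mathbb{F}_2$ or $\mathbb{F}_3$, where $H$ is the stabiliser of a nonsingular $1$-space.
\end{itemize}
Cases (a) and (c) are excluded by Lemmas \ref{l:sets} and \ref{l:par}. The groups in (b) are $2$-transitive, so $\O \setminus \{\a\}$ is a faithful suborbit. In (d), $H$ has a unique nonabelian composition factor, which arises from a component of Lie type in the defining characteristic. Lemma \ref{l:sub} gives $F(H)=1$, so $H$ has a unique minimal normal subgroup. This subgroup moves some point, contrary to \eqref{e:star}.
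\end{proof}

\begin{lem}\label{l:main}
We have $F(H) \ne 1$. For every prime divisor $p$ of $|F(H)|$, the module $M_p$ is a direct sum of at least three noncyclic irreducible $H$-modules. In particular, $M_p$ has rank at least $6$.
\end{lem}

\begin{proof}
By \eqref{e:star}, $\O$ is the union of the fixed point sets of the members of $\N(\a)$. Each of these sets contains $\a$ and has size at most $|\O|/3$, so $|\N(\a)| \geqs 4$. On the other hand, a maximal subgroup of an almost simple group has at most three nonabelian chief factors \cite[Lemma 8.2]{BLS}. Therefore $F(H) \ne 1$. The remaining assertions follow from Lemma \ref{l:third} and parts (i) and (iii) of Theorem \ref{t:main2}.
\end{proof}

\begin{lem}\label{l:perm}
Suppose $H$ has a subgroup $J \cong A_m$ with $m \geqs 5$, and let $p$ be a prime divisor of $|F(H)|$. Then the composition factors of $M_p$ as a $J$-module, counted with multiplicity, do not all occur among those of the natural permutation module $\mathbb{F}_p^m$.
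\end{lem}

\begin{proof}
The module $\mathbb{F}_p^m$ has one nontrivial composition factor and at most two trivial ones. By Lemma \ref{l:main}, $M_p$ has at least two nontrivial $J$-composition factors, or at least four trivial ones.
\end{proof}

We now show that no maximal subgroup is compatible with these restrictions.

\subsection{Alternating and sporadic groups}\label{ss:alt}

\begin{lem}\label{l:alt}
The group $G_0$ is not alternating.
\end{lem}

\begin{proof}
Suppose $G_0 = A_m$. Since $G$ has an elementary abelian subgroup of rank $6$, we have $m \geqs 12$ and $G \leqs S_m$. If $H$ is primitive on $\{1, \ldots, m\}$, then it has at most two minimal normal subgroups, contrary to Lemma \ref{l:main}. So by Lemma \ref{l:sets} we have $H = (S_2 \wr S_{m/2}) \cap G$. Here $M_2$ is a nonzero submodule of the permutation module for $A_{m/2} \leqs H$, which contradicts Lemma \ref{l:perm}.
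\end{proof}

\begin{lem}\label{l:spor}
The group $G_0$ is not sporadic.
\end{lem}

\begin{proof}
The maximal subgroups of $G$ are listed in \cite{Atlas,Wilson} (see \cite{DLP} for the completion of the list for the Monster). Since $M_p \leqs Z(O_p(H))$, we only need to consider the cases where $Z(O_p(H))$ has rank at least $6$. These are recorded in Table \ref{tab:spor}. In each case $Z(O_p(H))$ has at most two composition factors as an $H$-module, contrary to Lemma \ref{l:main}.
\end{proof}

\begin{table}[ht]
\[
\begin{array}{llc} \hline
Z(O_p(H)) & G_0 & \mbox{Composition length} \\ \hline
2^6 & {\rm M}_{24}, \, {\rm He}, \, {\rm HN}, \, {\rm Ru}, \, {\rm Fi}_{22}, \, {\rm Fi}_{23}, \, {\rm Fi}_{24}' & 1 \\
2^7 & {\rm Fi}_{22}, \, {\rm Fi}_{24}' \;\; (G \ne G_0) & 2 \\
2^9 & \mathbb{B} & 2 \\
2^{10} & {\rm Co}_2, \, {\rm Fi}_{22}, \, {\rm J}_4, \, \mathbb{M} & 1 \\
2^{11} & {\rm Co}_1, \, {\rm Fi}_{23}, \, {\rm Fi}_{24}', \, {\rm J}_4 & 1 \\
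2^{12} & {\rm Fi}_{24}' \;\; (G \ne G_0) & 2 \\
3^6 & {\rm Co}_1 & 1 \\
3^7 & {\rm Fi}_{24}' & 1 \\
3^8 & \mathbb{M} & 1 \\ \hline
\end{array}
\]
\caption{The sporadic cases where $Z(O_p(H))$ has rank at least $6$}
\label{tab:spor}
\end{table}

\subsection{Groups of Lie type}\label{ss:lie}

Finally, assume $G_0$ is a group of Lie type over $\mathbb{F}_q$ of characteristic $r$. By Lemmas \ref{l:inn} and \ref{l:main} we have $F(H_0) \ne 1$. By Lemmas \ref{l:par} and \ref{l:sub}, $H_0$ is not parabolic and it has no subnormal subgroup of Lie type in characteristic $r$. These conditions leave very few possibilities.

\begin{lem}\label{l:class}
The group $G_0$ is not classical.
\end{lem}

\begin{proof}
We apply Aschbacher's theorem \cite{Asch}, using the description of the geometric subgroups in \cite[Chapter 4]{KL}. The extra cases arising when $G$ contains an exceptional graph automorphism of ${\rm Sp}_4(q)$, or a triality automorphism of ${\rm P\O}_8^{+}(q)$, are given in \cite[Section 14]{Asch} and \cite{Kl} (see also \cite{BHR}).

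A non-geometric subgroup is excluded because $F(H_0) \ne 1$. In a non-parabolic geometric subgroup, any classical factor whose connected component is not a torus provides a subnormal subgroup of Lie type in characteristic $r$. So we are left with the following cases, where $\e = \pm$:
\begin{itemize}
\item[{\rm (a)}] $G_0 = {\rm L}_m^{\e}(q)$ and $H$ is of type ${\rm GL}_1^{\e}(q^m)$; or $G_0 = {\rm Sp}_4(q)$ with $q$ even.
\item[{\rm (b)}] $H$ is the normaliser of a group of symplectic type (Aschbacher's class $\mathcal{C}_6$), or $H$ is of type ${\rm O}_1(q) \wr S_m$ with $m \geqs 7$.
\item[{\rm (c)}] $G_0 = {\rm L}_m^{\e}(q)$ and $H$ is of type ${\rm GL}_1^{\e}(q) \wr S_m$.
\item[{\rm (d)}] $H$ is of type ${\rm O}_2^{\e}(q) \wr S_m$ with $m \geqs 4$.
\item[{\rm (e)}] $G_0 = {\rm P\O}_8^{+}(q)$ and $H_0 = (D_{2(q^2+1)/d})^2.2^2$ or $2^{3+6}.{\rm L}_3(2)$, where $d = (2,q-1)$.
\end{itemize}
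Let $p$ be a prime divisor of $|F(H)|$ and recall that $p \ne r$.

In (a), $M_p$ has rank at most $2$, because $H_0$ is metacyclic in the first case and $p$ is odd in the second. In (b), $F(H_0)$ is elementary abelian and irreducible as an $H_0$-module, so $M_p$ has composition length at most $2$ by Lemma \ref{l:inn}. Both conclusions contradict Lemma \ref{l:main}.

In (c) we have $M_p \leqs H_0 \leqs S.S_m$, where $S = (C_{q-\e})^{m-1}$ is the diagonal torus of ${\rm PGL}_m^{\e}(q)$. If $m \leqs 4$, then $M_p$ has rank at most $3+2=5$, contrary to Lemma \ref{l:main}. If $m \geqs 5$, then $H_0$ contains the group $A_m$ of even permutation matrices, and so $M_p \leqs S$. The elements of order dividing $p$ in $S$ form a quotient of the permutation module $\mathbb{F}_p^m$, so this contradicts Lemma \ref{l:perm}.

Next consider (d), where $H_0$ preserves a decomposition $V_1 \perp \cdots \perp V_m$ of the natural module into isometric $2$-spaces. The maximality of $H$ forces $q-\e \geqs 3$ (see \cite[Section 3.5]{KL} and \cite[Section 8.2]{BHR}). Let $z$ be a rotation of order $q-\e$. For $i \ne j$, let $z_{ij}$ act as $z$ on $V_i$ and $V_j$, and trivially on the other summands. The image of $z_{ij}$ lies in the abelian normal subgroup of $H_0$ consisting of rotations, so it is centralised by $M_p$.

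By Lemma \ref{l:inn}, each element of $M_p$ is the image of a similarity $y$, and we have $z_{ij}^y = \pm z_{ij}$. Hence $y$ stabilises the image $V_i+V_j$ of $z_{ij}^2-1$. This holds for all $i \ne j$, so $y$ stabilises each $V_i$. By restricting to a third summand, we see that $z_{ij}^y = z_{ij}$, so $y$ commutes with $z$ on each $V_i$. Therefore $M_p$ is contained in the maximal torus $\bar{S}$ of $\bar{G}$ determined by the decomposition. This torus has dimension $m$, so $m \geqs 6$ by Lemma \ref{l:main}. Now $H_0$ contains a subgroup $A_m$ permuting the summands, and the $p$-torsion subgroup of $\bar{S}$ has the same composition factors for $A_m$ as $\mathbb{F}_p^m$. This contradicts Lemma \ref{l:perm}.

Finally, consider (e). In the first case we take $p$ to be an odd prime divisor of $q^2+1$, and then $M_p$ has rank at most $2$. In the second case $p=2$ and $|Z(O_2(H_0))|=8$, so $M_2$ has rank at most $5$ by Lemma \ref{l:inn}. Again, both conclusions contradict Lemma \ref{l:main}.
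\end{proof}

\begin{lem}\label{l:ex}
The group $G_0$ is not an exceptional group of Lie type.
\end{lem}

\begin{proof}
By Lemma \ref{l:inn} we have $M_p \leqs H_0$ for every prime $p$. We apply the reduction theorem for maximal subgroups of exceptional groups \cite[Theorem 8]{LS}. Almost simple subgroups and the Borovik subgroup have $F(H_0)=1$. Subfield and twisted subgroups, and the normalisers of connected reductive subgroups other than tori, have a subnormal subgroup of Lie type in characteristic $r$. So either $H$ is one of the exotic local subgroups in \cite{CLSS}, or $H$ is the normaliser of a $\sigma$-stable maximal torus $\bar{S}$, as listed in \cite[Table 5.2]{LSS}.

In the exotic cases, $F(H_0)$ is one of $2^3$, $3^3$, $3^{3+3}$, $5^3$ and $2^{5+10}$. Its centre has rank at most $5$, contrary to Lemma \ref{l:main}.

In the remaining case, set $S = \bar{S}_{\sigma}$ and $W_0 = H_0/(H_0 \cap S)$. For every entry in \cite[Table 5.2]{LSS}, each abelian normal subgroup of $W_0$ is cyclic. Since $H_0 \cap S$ is normal in $H$ and the members of $\N_p(\a)$ are noncyclic, it follows that $M_p \leqs S$. So $S$ has rank at least $6$. From the same table, this implies that $\bar{G} = E_{\ell}$ with $\ell \in \{6,7,8\}$, $S = (C_{q \pm 1})^{\ell}$ and $W_0$ is the full Weyl group.

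Thus $M_p$ is a submodule of the reduction modulo $p$ of a reflection lattice for $W_0$. This reduction is irreducible unless $(\ell,p) = (6,3)$ or $(7,2)$, in which case it has two composition factors. This contradicts Lemma \ref{l:main}.
\end{proof}

By the classification of finite simple groups, Lemmas \ref{l:alt}--\ref{l:ex} exhaust the possibilities for $G_0$. This proves Theorem \ref{t:as}, and Theorem \ref{t:main1} now follows from Theorem \ref{t:red}.

\begin{proof}[Proof of Corollary \ref{c:galois}]
We may assume $\deg f \geqs 2$. The Galois group $G$ of $f$ acts primitively on the roots, and the irreducible factors of $f$ over $k(a)$ correspond to the orbits of $G_a$. The splitting field over $k(a)$ of such a factor is the fixed field of the kernel of $G_a$ on the corresponding orbit. Now apply Theorem \ref{t:main1}.
\end{proof}

\end{document}
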